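# Weak sequential completeness of Lipschitz-free spaces: reflexive spaces, $\ell_1$ and $L_1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Y$ be a Banach space with Pełczyński's property (u) that does not contain $\ell_1$. We prove that the Lipschitz-free space $\mathcal F(M)$ has property (V\*), and hence is weakly sequentially complete, for every $M\subset Y^*$. This covers all subsets of reflexive spaces, of $\ell_1$, of the trace class and of $H^1$. If $M$ is proper, or is a subset of $\ell_p$ with $1\le p<\infty$, we obtain the stronger property (X), which solves a problem of Godefroy and Lerner. In contrast, $\mathcal F(L_1)$ contains every separable Banach space. So the hypothesis on $\ell_1$ is necessary, and a question of Dutrieux and Ferenczi has a negative answer.

## 1. Introduction

All Banach spaces are real. A series $\sum z_j$ in a Banach space $Z$ is *weakly unconditionally Cauchy* (WUC) if $\sum|z^*(z_j)|<\infty$ for all $z^*\in Z^*$. Equivalently, the finite sums $\sum\pm z_j$ are uniformly bounded. We use three classical properties.

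* A set $\Gamma\subset Z$ is a *V\*-set* if $\sup_{z\in\Gamma}|z_j^*(z)|\to0$ for every WUC series $\sum z_j^*$ in $Z^*$. Such sets are bounded. The space $Z$ has *property (V\*)* if its V\*-sets are relatively weakly compact.
* Call $\Lambda\in Z^{**}$ *WUC-additive* if $\Lambda(w^*\text{-}\sum z_j^*)=\sum\Lambda(z_j^*)$ for every WUC series in $Z^*$. The space $Z$ has *property (X)* of Godefroy and Talagrand if every WUC-additive $\Lambda$ belongs to $Z$.
* The space $Z$ has *property (u)* if for every weakly Cauchy sequence $(z_j)$ there is a WUC series $\sum y_k$ with $z_j-\sum_{k\le j}y_k\to0$ weakly.

Property (X) is strictly stronger than (V\*), and (V\*) implies weak sequential completeness; see [KP] and the references there.

### Previous results

Using a theorem of Bourgain [Bo], Cúth, Doucha and Wojtaszczyk [CDW] proved that $\mathcal F(\mathbb R^n)$ is weakly sequentially complete. Kochanek and Pernecká [KP] proved that $\mathcal F(M)$ has (V\*) when $M$ is a compact subset of a superreflexive space. The strongest later results that I know are the following.

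* Aliaga, Noûs, Petitjean and Procházka [ANPP] showed that weak sequential completeness is compactly determined. Hence it holds for $\mathcal F(X)$ whenever $X$ is superreflexive.
* Aliaga, Pernecká and Quero [APQ] proved (V\*) for free spaces over Hilbert spaces, Carnot groups, and complete locally compact purely 1-unrectifiable spaces. They asked whether (V\*) is compactly determined.
* Jung, Petitjean, Procházka and Quilis [JPPQ] proved (V\*) over spaces of finite Nagata dimension, and over compact spaces with an upper gradient structure modelled on a superreflexive space.
* Braga, Gartland, Lancien, Motakis, Pernecká and Schlumprecht [B+] proved that $\mathcal F(M)$ is $L$-embedded in its bidual when $M$ is proper and geodesic with locally finite $\mathcal H^1$-measure.

Thus, to my knowledge, the superreflexive spaces were the only Banach spaces $X$ for which $\mathcal F(X)$ was known to be weakly sequentially complete. On the negative side, Cúth and Kalenda [CK] recently showed that $\mathcal F(\ell_1)$ is not complemented in its bidual.

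The paper [KP] records two motivating questions. Godefroy and Lerner [GL] asked whether $\mathcal F(\mathbb R^n)$ has property (X) for $n>1$. Dutrieux and Ferenczi [DF] asked whether a Banach space $X$ must contain a bi-Lipschitz copy of $c_0$ if $\mathcal F(X)$ contains every separable Banach space. I know of no earlier solution of either.

### New results

Call a Banach space *admissible* if it has property (u) and contains no isomorphic copy of $\ell_1$.

**Theorem A.** *Let $Y$ be admissible and let $M\subset Y^*$ be nonempty.*

1. *$\mathcal F(M)$ has property (V\*). In particular, it is weakly sequentially complete.*
2. *If $M$ is proper (for instance, compact), then $\mathcal F(M)$ has property (X).*

*Moreover, $\mathcal F(M)$ has property (X) for every nonempty $M\subset\ell_p$, $1\le p<\infty$. In particular, $\mathcal F(\mathbb R^n)$ has property (X).*

Reflexive spaces are admissible. So part 1 removes compactness from the theorem of [KP] and replaces superreflexivity by a condition weaker than reflexivity. Part 2 strengthens its conclusion.

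Part 1 also applies to the following nonreflexive spaces and all their subsets.

* Every space with an unconditional basis and no copy of $c_0$, such as $\ell_1$. Such a space is isomorphic to the dual of a space with a shrinking unconditional basis, which is admissible [AK, Chapter 3].
* The dual of every M-embedded space, since M-embedded spaces are Asplund and have (u) [HWW, §III.3]. Examples are $\ell_1$-sums of reflexive spaces, the trace class, and the Hardy space $H^1$.

**Theorem B.** *There is a compact set $M\subset L_1[0,1]$ such that $\mathcal F(M)$ contains an isomorphic copy of every separable Banach space.*

Hence neither (V\*) nor weak sequential completeness passes from $X$ to $\mathcal F(X)$ in general.

Theorem B answers the Dutrieux–Ferenczi question negatively. Indeed, a separable Banach space that bi-Lipschitz embeds into a dual space embeds into it linearly [HM]. Since $L_1\subset C[0,1]^*$ and the latter is weakly sequentially complete, $L_1$ contains no bi-Lipschitz copy of $c_0$.

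If $Y$ contains $\ell_1$, then $Y^*$ contains $L_1$ by the Pełczyński–Hagler theorem [Ha]. The two theorems therefore give a dichotomy.

**Corollary C.** *Let $Y$ have property (u). If $Y$ does not contain $\ell_1$, then $\mathcal F(Y^*)$ has (V\*). If $Y$ contains $\ell_1$, then $\mathcal F(Y^*)$ contains every separable Banach space.*

Property (u) cannot simply be dropped. The James space $J$ is a separable dual that is not weakly sequentially complete, and it embeds into $\mathcal F(J)$ [GK].

### Sources of the ideas

Damping test functions by scalar factors to produce a WUC series is Bourgain's idea [Bo], also used in [KP]. We combine it with a single control measure and a stopping rule, so no uniform convexity is needed. The hypothesis "(u) and no $\ell_1$" appears in the work of Cembranos, Kalton, Saab and Saab on $C(K,Y)$ [CKSS]. The tightness arguments adapt those of Kalton [Ka] and [ANPP]. For Theorem B we use averaging over cosets, as Khot and Naor [KN] did for transportation cost on the Hamming cube.

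## 2. Notation and a criterion for weak\* continuity

For a pointed metric space $M$ we have $\mathcal F(M)^*=\mathrm{Lip}_0(M)$. On bounded sets, the weak\* topology is that of pointwise convergence. If $0\in N\subset M$, then $\mathcal F(N)\subset\mathcal F(M)$ isometrically, by McShane's extension theorem.

Let $X\ne\{0\}$ be a separable Banach space. For a locally Lipschitz $f:X\to\mathbb R$, put
$$\operatorname{lip}f(x)=\limsup_{y\to x}\frac{|f(y)-f(x)|}{\|y-x\|}.$$
The map $f\mapsto \operatorname{lip}f$ is pointwise sublinear, and
$$\operatorname{Lip}f=\sup_X\operatorname{lip}f,\qquad \operatorname{lip}(fg)\le|f|\operatorname{lip}g+|g|\operatorname{lip}f .$$

For nonempty $A\subset X$ and $r>0$, let
$$[A]_r=\{x:\operatorname{dist}(x,A)\le r\},\qquad \theta_{A,r}=\min\{1,(2-\operatorname{dist}(\cdot,A)/r)^+\}.$$
The function $\theta_{A,r}$ is $1/r$-Lipschitz, equals $1$ on $[A]_r$, and vanishes outside $[A]_{2r}$. Write $\theta_R=\theta_{\{0\},R}$. For $f$ in the unit ball of $\mathrm{Lip}_0(X)$, the product rule gives
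$$\operatorname{Lip}(\theta_Rf)\le3,\qquad \operatorname{Lip}((1-\theta_R)f)\le3,\qquad\|\theta_Rf\|_\infty\le2R. \tag{1}$$

If $h_k\in \mathrm{Lip}_0(X)$ are $L$-Lipschitz and the sets $\{h_k\ne0\}$ are pairwise disjoint, then $\sum_k|h_k(x)-h_k(y)|\le2L\|x-y\|$. Thus a bounded disjointly supported sequence forms a WUC series.

Call $\Lambda\in\mathrm{Lip}_0(X)^*$ *tight* if for all $r,\varepsilon>0$ there is a finite $F\subset X$ such that
$$|\Lambda(f)|\le\varepsilon\operatorname{Lip}f\quad\text{whenever } f\in\mathrm{Lip}_0(X)\text{ vanishes on }[F]_r .$$

Theorem A will follow from this criterion.

**Theorem 1.** *Let $Y$ be admissible and let $X$ be a separable closed subspace of $Y^*$. Every tight WUC-additive $\Lambda\in\mathrm{Lip}_0(X)^*$ belongs to $\mathcal F(X)$.*

## 3. Four lemmas

**Lemma 2.** *If $\Lambda$ is tight and $\varepsilon>0$, there is a compact set $K\ni0$ such that $|\Lambda(f)|\le\varepsilon\operatorname{Lip}f$ whenever $f$ vanishes on $[K]_r$ for some $r>0$.*

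*Proof.* By tightness, choose $R$ such that $|\Lambda(g)|\le(\varepsilon/6)\operatorname{Lip}g$ for all $g$ vanishing on $RB_X$. Put $L_k=3+2R\sum_{i=1}^k2^i$. For $k\ge1$, choose a finite set $F_k\ni0$ such that
$$|\Lambda(g)|\le\varepsilon2^{-k-2}L_k^{-1}\operatorname{Lip}g$$
for all $g$ vanishing on $[F_k]_{2^{-k}}$. Set $\pi_0=\theta_R$ and $\pi_k=\pi_{k-1}\theta_{F_k,2^{-k}}$.

Let $\operatorname{Lip}f\le1$. By (1), $\operatorname{Lip}(\pi_kf)\le L_k$. The function $(\pi_{k-1}-\pi_k)f$ is $2L_k$-Lipschitz and vanishes on $[F_k]_{2^{-k}}$. Hence, for all $k$,
$$|\Lambda(f-\pi_kf)|\le\frac\varepsilon2+\sum_{i\ge1}\varepsilon2^{-i-1}=\varepsilon .$$

The function $\pi_k$ vanishes outside $C_k=\bigcap_{i=1}^k[F_i]_{2^{1-i}}$. The set $K=\bigcap_kC_k$ is closed and totally bounded, hence compact. Any sequence with $x_k\in C_k$ is totally bounded, so it has a cluster point in $K$. Thus, given $r>0$, we have $C_k\subset[K]_r$ for large $k$. If $f$ vanishes on $[K]_r$, then $\pi_kf=0$ for such $k$. ∎

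**Lemma 3.** *For every $\Lambda\in\mathrm{Lip}_0(X)^*$ there is a positive linear functional $m$ on $\ell_\infty(X)$ with $|\Lambda(f)|\le m(\operatorname{lip}f)$ for all $f\in \mathrm{Lip}_0(X)$.*

*Proof.* The functional $N(g)=\|\Lambda\|\sup_Xg^+$ on $\ell_\infty(X)$ is monotone and sublinear, and $\Lambda(f)\le N(\operatorname{lip}f)$. Put
$$p(g)=\inf\{N(g+\operatorname{lip}f)-\Lambda(f):f\in\mathrm{Lip}_0(X)\}.$$
Then $-N(-g)\le p(g)\le N(g)$, and $p$ is sublinear. By Hahn–Banach there is a linear $m\le p$. For $g\ge0$ we have $m(-g)\le N(-g)=0$, so $m$ is positive. Finally, $m(-\operatorname{lip}f)\le p(-\operatorname{lip}f)\le-\Lambda(f)$. Apply this to $\pm f$. ∎

Now suppose $X\subset Y^*$. Let $\mathcal S$ be the set of Fréchet differentiable $f\in\mathrm{Lip}_0(X)$ for which there are a finite-dimensional subspace $E\subset Y$ and a Lipschitz map $\gamma:X\to B_E$ with
$$f'(x)v=\langle\gamma(x),v\rangle\qquad(x,v\in X).$$

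**Lemma 4.** *$\mathcal S$ is a weak\* dense subset of the unit ball of $\mathrm{Lip}_0(X)$.*

*Proof.* Functions in $\mathcal S$ are 1-Lipschitz. Let $\operatorname{Lip}f<1$ and let $F\subset X$ be finite with $0\in F$. Choose a finite-dimensional $E\subset Y$ such that the restriction map $\rho:Y^*\to E^*$ satisfies
$$\|\rho x-\rho y\|\ge\operatorname{Lip}(f)\|x-y\|\qquad(x,y\in F).$$
Then $\rho x\mapsto f(x)$ is a well-defined 1-Lipschitz function on $\rho(F)$.

Extend it to a 1-Lipschitz function on $E^*$, convolve with a smooth probability density of small support, and subtract the value at $0$. The resulting function $h$ has a Lipschitz derivative $h':E^*\to B_{E^{**}}=B_E$. So $h\circ\rho|_X\in\mathcal S$, and it is as close to $f$ on $F$ as we wish. ∎

Admissibility is used only in the next lemma. We need the following theorem of Talagrand [Ta].

> If $(\xi_j)$ is a uniformly bounded sequence of strongly measurable functions from a finite measure space to a Banach space, there are $\zeta_j\in\operatorname{conv}\{\xi_i:i\ge j\}$ such that, for almost every $\omega$, either $(\zeta_j(\omega))$ is weakly Cauchy or one of its tails is equivalent to the unit vector basis of $\ell_1$.

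**Lemma 5.** *Let $Y$ be admissible, let $\nu$ be a finite Borel measure on a compact metric space $\Omega$, and let $\xi_j:\Omega\to B_Y$ be continuous. There are $\eta_j\in\operatorname{conv}\{\xi_i:i\ge j\}$ such that $\sum_j(\eta_{j+1}(\omega)-\eta_j(\omega))$ is WUC for $\nu$-almost every $\omega$.*

For reflexive $Y$ this is immediate from Mazur's theorem in the reflexive space $L_2(\nu;Y)$.

*Proof.* Say that a sequence $(s_j)$ *has WUC increments* if $\sum(s_{j+1}-s_j)$ is WUC. This property passes to successive convex blocks $\sum_{i\in I_j}\lambda_is_i$, where $I_1<I_2<\cdots$, because taking such blocks does not increase the total variation of a scalar sequence. It is also preserved by absolutely summable perturbations.

It follows that every weakly Cauchy sequence $(z_j)$ in $Y$ has successive rational convex blocks with WUC increments. Indeed, (u) gives a sequence $(s_j)$ with WUC increments such that $z_j-s_j\to0$ weakly. Mazur's theorem then gives successive rational convex blocks of $(z_j-s_j)$ with summable norms.

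Let $\zeta_j$ be given by Talagrand's theorem. Since $Y$ does not contain $\ell_1$, the sequence $(\zeta_j(\omega))$ is weakly Cauchy almost everywhere. Let $P_j$ be the countable discrete set of finitely supported rational probability vectors on $\{j,j+1,\dots\}$. Consider the set of all
$$(\omega,(a^j)_j)\in\Omega\times\prod_jP_j$$
for which $\big(\sum_ia^j_i\zeta_i(\omega)\big)_j$ has WUC increments. This set is Borel, because it is defined by the boundedness of a countable family of continuous functions. By the previous paragraph, almost all of its $\omega$-sections are nonempty.

By the Jankov–von Neumann theorem [Ke, 18.1], a Borel subset of a product of Polish spaces has a universally measurable selector on its projection. So we obtain $\nu$-measurable functions $s_j$ such that, almost everywhere, $s_j(\omega)\in\operatorname{conv}\{\zeta_i(\omega):i\ge j\}$ and $(s_j(\omega))$ has WUC increments. In particular, $\zeta_j(\omega)-s_j(\omega)\to0$ weakly almost everywhere.

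All these functions take values in a separable closed subspace $Y_0\subset Y$. Functionals on $L_1(\nu;Y_0)$ are represented by bounded weak\* measurable $Y_0^*$-valued functions. By dominated convergence, $\zeta_j-s_j\to0$ weakly in $L_1(\nu;Y_0)$. Choose successive convex blocks with
$$\Big\|\sum_{i\in I_j}\lambda_i(\zeta_i-s_i)\Big\|_{L_1(\nu;Y_0)}\le2^{-j},$$
and put $\eta_j=\sum_{i\in I_j}\lambda_i\zeta_i$. Almost everywhere, $(\eta_j(\omega))$ is an absolutely summable perturbation of a sequence of successive convex blocks of $(s_j(\omega))$. So it has WUC increments. ∎

## 4. Proof of Theorem 1

Let $\Lambda$ be tight and WUC-additive.

**Claim.** *If $f_j\in\mathcal S$ and $f_j\to f$ pointwise, then $\Lambda(f_j)\to\Lambda(f)$.*

The claim implies the theorem. The unit ball of $\mathrm{Lip}_0(X)$ is weak\* metrizable. Suppose $h_k\to h$ in this ball. By Lemma 4 and the claim, there are $f_k\in\mathcal S$ at weak\* distance less than $1/k$ from $h_k$ with $|\Lambda(f_k-h_k)|<1/k$. Applying the claim again gives $\Lambda(h_k)\to\Lambda(h)$. So $\Lambda$ is weak\* continuous on the unit ball, and $\Lambda\in\mathcal F(X)$ by the Banach–Dieudonné theorem.

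Suppose the claim fails. After passing to a subsequence and possibly replacing $\Lambda$ by $-\Lambda$, we have $\Lambda(f_j-f)\ge\alpha>0$ for all $j$. Fix $0<\varepsilon<\alpha/14$. Take $K$ from Lemma 2 and $m$ from Lemma 3.

**Step 1: a control measure.** Let $\gamma_j:X\to B_{E_j}$ witness that $f_j\in\mathcal S$. The space $\Omega=\prod_jB_{E_j}$ is compact and metrizable. Define $J:X\to\Omega$ by $Jx=(\gamma_j(x))_j$. By the Riesz theorem there is a finite Borel measure $\nu$ with
$$\int g\,d\nu=m(g\circ J)\qquad(g\in C(\Omega)).$$

Apply Lemma 5 to the coordinate maps $\xi_j$ of $\Omega$ to obtain $\eta_j$. Let $g_j$ be the convex combination of the $f_i$ with the same coefficients as $\eta_j$. Then $\operatorname{Lip}g_j\le 1$, $g_j\to f$ uniformly on $K$, and
$$\Lambda(g_j-f)\ge\alpha,\qquad g_j'(x)v=\langle\eta_j(Jx),v\rangle .$$

Put
$$w_n(\omega)=\max_{|t_j|\le1}\Big\|\sum_{j<n}t_j\big(\eta_{j+1}(\omega)-\eta_j(\omega)\big)\Big\|.$$
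These functions are continuous and nondecreasing in $n$, and each $w_n\circ J$ is Lipschitz. Moreover $\sup_nw_n<\infty$ almost everywhere. Choose $\beta>0$ with $\nu\{\sup_nw_n>\beta\}\le\varepsilon$, and let $\chi(t)=\min\{1,(\beta+1-t)^+\}$. Then
$$m(1-\chi\circ w_n\circ J)\le\varepsilon\quad\text{for all }n. \tag{2}$$

**Step 2: cutoffs.** Start with $n_0=1$ and $r_0=1$. For $k\ge1$, do the following in order.

* Put $\psi_k=\chi\circ w_{n_{k-1}}\circ J$.
* Choose $0<r_k<r_{k-1}/2$ with $r_k\operatorname{Lip}\psi_k\le2^{-k}$.
* Choose $n_k>n_{k-1}$ such that $e_k=g_{n_k}-f$ satisfies $|e_k|\le r_k$ on $K$.

Set
$$\kappa_k=\theta_{K,r_k},\qquad\varphi_k=\psi_k\kappa_k,\qquad u_k=\varphi_ke_k .$$
The functions $\varphi_k:X\to[0,1]$ are nonincreasing in $k$. Since $\operatorname{Lip}e_k\le2$, we have $|e_k|\le5r_k$ on $[K]_{2r_k}$. Hence $u_k\in \mathrm{Lip}_0(X)$, $u_k\to0$ uniformly, and
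$$\operatorname{Lip}(\kappa_ke_k)\le7,\qquad\operatorname{Lip}((1-\kappa_k)e_k)\le7. \tag{3}$$

The function $\operatorname{lip}\kappa_k$ vanishes outside $A_k=\{r_k\le\operatorname{dist}(\cdot,K)\le2r_k\}$, and these sets are pairwise disjoint. Therefore, at every point,
$$\sum_k|e_k|\operatorname{lip}\varphi_k\le\sum_k\big(5\cdot2^{-k}+5\cdot\mathbf 1_{A_k}\big)\le10. \tag{4}$$

**Step 3: the series $\sum(u_{k+1}-u_k)$ is WUC.** Let $H=\sum_{k=1}^Ls_k(u_{k+1}-u_k)$ with $s_k=\pm1$, and fix $x\in X$. Replacing each cutoff $\varphi_k$ in $H$ by its value at $x$ gives the function
$$H_x=\sum_{k=1}^Ls_k\varphi_k(x)(g_{n_{k+1}}-g_{n_k})+\sum_{k=1}^Ls_k\big(\varphi_{k+1}(x)-\varphi_k(x)\big)e_{k+1}.$$
We have $H-H_x=\sum_{k=1}^{L+1}c_k(\varphi_k-\varphi_k(x))e_k$ with $|c_k|\le2$. So (4) gives $\operatorname{lip}(H-H_x)(x)\le20$.

The second sum in $H_x$ is 2-Lipschitz, because $(\varphi_k(x))_k$ is monotone in $[0,1]$. The first sum is differentiable, and its derivative at $x$ is represented by
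$$\sum_{k=1}^Ls_k\varphi_k(x)\sum_{n_k\le j<n_{k+1}}\big(\eta_{j+1}(Jx)-\eta_j(Jx)\big). \tag{5}$$
This is zero if all $\varphi_k(x)$ vanish. Otherwise, let $l\le L$ be the largest index with $\varphi_l(x)>0$. Then $w_{n_{l-1}}(Jx)\le\beta+1$, so the terms with $k\le l-2$ have a sum of norm at most $\beta+1$. The terms with $k=l-1$ and $k=l$ each have norm at most $2$. Thus (5) has norm at most $\beta+5$.

Altogether $\operatorname{Lip}H\le\beta+27$, so the series is WUC. Its pointwise sum is $-u_1$. By WUC-additivity,
$$\Lambda(u_k)\to0. \tag{6}$$

**Step 4: conclusion.** Write
$$e_k=u_k+(1-\kappa_k)e_k+(1-\psi_k)\kappa_ke_k .$$
The second term vanishes on $[K]_{r_k}$. By (3) and the choice of $K$, we get $|\Lambda((1-\kappa_k)e_k)|\le7\varepsilon$. For the third term,
$$\operatorname{lip}\big((1-\psi_k)\kappa_ke_k\big)\le7(1-\psi_k)+5\cdot2^{-k}.$$
Using Lemma 3 and (2), we obtain
$$\alpha\le\Lambda(e_k)\le\Lambda(u_k)+14\varepsilon+5\cdot2^{-k}m(1).$$
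By (6), $\alpha\le14\varepsilon$, a contradiction. ∎

## 5. Proof of Theorem A

After a translation we may assume that the base point of $M$ is $0$.

### Property (V\*)

Let $\Gamma\subset\mathcal F(M)$ be a V\*-set. Bounded operators preserve V\*-sets, so it is a V\*-set in $Z=\mathcal F(Y^*)$. By the Eberlein–Šmulian theorem we may assume that $\Gamma$ is countable.

Every separable subspace of a Banach space $Z$ lies in a separable closed subspace $Z_0$ admitting a bounded linear extension operator $Z_0^*\to Z^*$ [HM, SY]. Choose such a $Z_0\supset\Gamma$. WUC series in $Z_0^*$ extend to WUC series in $Z^*$, so $\Gamma$ is a V\*-set in $Z_0$. Also $Z_0\subset\mathcal F(X)$ for some separable closed subspace $X\subset Y^*$. Hence $\Gamma$ is a V\*-set in $\mathcal F(X)$.

Put $p(f)=\sup_{\mu\in\Gamma}|\langle f,\mu\rangle|$ for $f\in\mathrm{Lip}_0(X)$. This seminorm is weak\* lower semicontinuous, and $p(h_k)\to0$ for every WUC series $\sum h_k$. Let $\Lambda$ lie in the weak\* closure of $\Gamma$ in $\mathcal F(X)^{**}$, so that $|\Lambda|\le p$. We must show that $\Lambda\in\mathcal F(X)$, and we check the hypotheses of Theorem 1.

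*WUC-additivity.* Let $\sum h_j$ be WUC. If $p(\sum_{j>n}h_j)$ did not tend to $0$, lower semicontinuity would give successive finite intervals $I_k$ with $\inf_kp(\sum_{j\in I_k}h_j)>0$. This is impossible, because the block sums form a WUC series. Hence $\Lambda(\sum_{j>n}h_j)\to0$.

*Tightness.* Fix $r,\varepsilon>0$. We first claim that there is $R$ such that
$$p(f)\le(\varepsilon/6)\operatorname{Lip}f\quad\text{whenever }f\text{ vanishes on }RB_X. \tag{7}$$
Otherwise, for each $R$ there is a 1-Lipschitz $f$ vanishing on $RB_X$ with $p(f)>\varepsilon/6$. By (1), $\theta_Sf\to f$ weak\* as $S\to\infty$, so $p(\theta_Sf)>\varepsilon/6$ for some $S>R$. Repeating this with $2S$ in place of $R$ produces disjointly supported 3-Lipschitz functions on which $p>\varepsilon/6$. They form a WUC series, a contradiction.

Next let $F_1\subset F_2\subset\cdots$ be finite sets with dense union in $X$. We claim that, for some $n$,
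$$p(g)\le\varepsilon/2\quad\text{whenever }\operatorname{Lip}g\le3,\ \|g\|_\infty\le2R,\text{ and }g=0\text{ on }[F_n]_r. \tag{8}$$
Otherwise, given $n$, take $g$ violating (8). The functions $\theta_{F_l,r/2}\,g$ are $(3+4R/r)$-Lipschitz and tend to $g$ pointwise as $l\to\infty$. So $p(\theta_{F_l,r/2}\,g)>\varepsilon/2$ for some $l>n$, and this function vanishes outside $[F_l]_r\setminus[F_n]_r$. Repeating with $l$ in place of $n$ gives a bounded disjointly supported sequence on which $p>\varepsilon/2$, again a contradiction.

If $f$ is 1-Lipschitz and vanishes on $[F_n]_r$, then (1), (7) and (8) give
$$|\Lambda(f)|\le p(\theta_Rf)+p((1-\theta_R)f)\le\varepsilon .$$
Thus $\Lambda$ is tight, and part 1 is proved.

### Property (X)

If $M$ is proper, let $X\subset Y^*$ be a separable closed subspace containing $M$. If $M\subset\ell_p$, let $X=\ell_p$, which is the dual of an admissible space.

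Let $\Lambda_0\in\mathrm{Lip}_0(M)^*$ be WUC-additive. Then $\Lambda(f)=\Lambda_0(f|_M)$ is WUC-additive on $\mathrm{Lip}_0(X)$. It suffices to prove that $\Lambda$ is tight. Indeed, Theorem 1 then gives $\Lambda\in\mathcal F(X)$. Since $\Lambda$ annihilates all functions vanishing on $M$, it belongs to $\mathcal F(M)$, and it represents $\Lambda_0$ by McShane's theorem.

We use the following observation. Let $\mathcal G\subset\mathrm{Lip}_0(X)$, and let $\sigma_n\to1$ pointwise. Suppose that $\sum_n(\sigma_{n+1}-\sigma_n)g_n$ is a WUC series in $\mathrm{Lip}_0(X)$ for every sequence $(g_n)$ in $\mathcal G$. Then
$$\sup_{g\in\mathcal G}|\Lambda((1-\sigma_N)g)|\to0. \tag{9}$$
To see this, put $t_n=\sup_{g\in\mathcal G}|\Lambda((\sigma_{n+1}-\sigma_n)g)|$. Choosing $g_n$ that attain at least $\frac12\min(t_n,1)$ shows that $\sum\min(t_n,1)<\infty$. By WUC-additivity, the supremum in (9) is at most $\sum_{n\ge N}t_n$, which tends to $0$.

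Fix $r,\varepsilon>0$. Apply (9) with $\mathcal G$ the unit ball and $\sigma_n=\theta_{2^n}$. The hypothesis holds because the terms are 6-Lipschitz, and the even terms and the odd terms are each disjointly supported. We obtain $R$ such that
$$|\Lambda((1-\theta_R)f)|\le(\varepsilon/2)\operatorname{Lip}f\quad\text{for all }f. \tag{10}$$

*The proper case.* Choose a finite $F$ with $M\cap2RB_X\subset[F]_r$. If $f$ vanishes on $[F]_r$, then $\theta_Rf$ vanishes on $M$. So (10) proves tightness.

*The case $X=\ell_p$.* Let $h:[0,\infty)\to[0,1]$ be smooth and nonincreasing, with $h(0)=1$ and $h=0$ on $[(r/2)^p,\infty)$. Put
$$\tau_n(x)=\sum_{i>n}|x_i|^p,\qquad\sigma_n=h\circ\tau_n,\qquad\mathcal G=\{\theta_Rf:\operatorname{Lip}f\le1\}.$$
Then $\sigma_n\uparrow1$ pointwise.

Differentiate along any line parametrized with unit speed. At almost every point of the line lying in $2RB_X$, we have $\tau_n'=\sum_{i>n}(|x_i|^p)'$, and Hölder's inequality gives $\sum_i|(|x_i|^p)'|\le p(2R)^{p-1}$. So the sequence $(\tau_n')_n$ has supremum norm and total variation at most $p(2R)^{p-1}$. Since $(\tau_n)_n$ is monotone, the sequence $(h'(\tau_n))_n$ has supremum norm and total variation at most $\int|h''|$. Therefore $\sum_n|\sigma_{n+1}'-\sigma_n'|\le C$ at these points, where $C$ depends only on $p,R,h$.

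For $g_n\in\mathcal G$, it follows from (1) that
$$\sum_n\big|\big((\sigma_{n+1}-\sigma_n)g_n\big)'\big|\le2RC+3$$
almost everywhere on every line. So the series is WUC, and (9) gives $N$ with $|\Lambda((1-\sigma_N)g)|\le\varepsilon/2$ for all $g\in\mathcal G$.

Let $F$ be a finite $r/2$-net of the ball of radius $2R$ in the span of the first $N$ unit vectors. Then $\sigma_N\theta_R$ vanishes outside $[F]_r$. If $f$ is 1-Lipschitz and vanishes on $[F]_r$, then $\theta_Rf=(1-\sigma_N)\theta_Rf$. Together with (10), this gives $|\Lambda(f)|\le\varepsilon$. ∎

## 6. Proof of Theorem B

For positive numbers $b_k\to0$, consider the compact group
$$T=\prod_{k\ge0}\mathbb R/b_k\mathbb Z$$
with the supremum metric. In a group with an invariant metric, $|x|$ denotes the distance from $x$ to $0$.

We show that $\mathcal F(T)$ is universal for every choice of $(b_k)$. We then construct a compact group $G$ with $\mathcal F(T)\subset\mathcal F(G)$, and embed $G$ into $L_1$ when $(b_k)$ decreases fast enough.

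### 6.1. Universality of $\mathcal F(T)$

**Lemma 6.** *Every separable Banach space $Z$ embeds isomorphically into $\mathcal F(T)$.*

*Proof.* Godefroy and Ozawa [GO, Theorem 4] proved that if $K\subset Z$ is closed and convex, contains $0$, and has dense linear span, then $Z$ embeds linearly isometrically into $\mathcal F(K)$. It suffices to find such a $K$ that bi-Lipschitz embeds into $T$.

Let $(z_n)_{n\ge1}$ be unit vectors with dense span, and put $Z_n=\operatorname{span}\{z_1,\dots,z_n\}$. Partition $\{0,1,\dots\}$ into finite sets $I_n$, and choose norm-one functionals $z_k^*$, so that
$$\max_{k\in I_n}|z_k^*(v)|\ge\tfrac34\|v\|\qquad(v\in Z_n).$$
Choose positive numbers $s_n\downarrow0$ with $s_n\le\frac12\min_{k\in I_n}b_k$. The set
$$K=\Big\{\sum_nt_nz_n:|t_n|\le2^{-n-4}s_n\Big\}$$
is compact and convex, contains $0$, and has dense span. The homomorphism $\Theta:Z\to T$ given by $\Theta z=(z_k^*(z)\bmod b_k)_k$ is 1-Lipschitz.

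Let $0\ne v\in K-K$. Since $\|v\|\le s_1$, there is $n$ with $s_{n+1}<\|v\|\le s_n$. Then $\operatorname{dist}(v,Z_n)\le s_{n+1}/8\le\|v\|/8$. So for some $k\in I_n$,
$$\frac{b_k}2\ge|z_k^*(v)|\ge\Big(\frac34\cdot\frac78-\frac18\Big)\|v\|\ge\frac{\|v\|}2.$$
Hence $|\Theta v|\ge\|v\|/2$, and $\Theta|_K$ is bi-Lipschitz. ∎

### 6.2. The group $G$

We define normed spaces $V_n$, each isometric to $\ell_1^{2^n}$. Let $V_0=\mathbb R$. Given $V_n$, fix an isometric identification of it with $\ell_1^N$, where $N=2^n$. Let $V_{n+1}=V_n\oplus\mathbb R^N$ with the norm
$$\|(a,d)\|=\sum_{j=1}^N\max(|a_j|,|d_j|).$$
This space is isometric to $\ell_1^{2N}$, because $\max(|s|,|t|)=\frac12(|s+t|+|s-t|)$.

Define contractions $Q_n:V_n\to\ell_\infty^{n+1}$ by
$$Q_0a=a,\qquad Q_{n+1}(a,d)=\Big(Q_na,\sum_jd_j\Big).$$
Every vector has a preimage under $Q_n$ of the same norm. For the induction step, suppose $Q_na=t$ and $\|a\|=\|t\|$, and let $s\in\mathbb R$. Choose a probability vector $\lambda$ with $|a_j|=\lambda_j\|a\|$. Then $Q_{n+1}(a,s\lambda)=(t,s)$ and $\|(a,s\lambda)\|=\max(\|t\|,|s|)$.

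Define lattices by $\mathcal L_0=b_0\mathbb Z$ and $\mathcal L_{n+1}=\mathcal L_n\oplus b_{n+1}\mathbb Z^{2^n}$. Give $G_n=V_n/\mathcal L_n$ the quotient metric. As a group, $G_{n+1}=G_n\times(\mathbb R/b_{n+1}\mathbb Z)^{2^n}$, and
$$|(a,0)|=|a|\le|(a,d)|\le|a|+2^{n-1}b_{n+1}. \tag{11}$$

Assume that $2^nb_{n+1}\le2^{-n}$ for all $n$. Let
$$G=G_0\times\prod_{n\ge0}(\mathbb R/b_{n+1}\mathbb Z)^{2^n},\qquad|x|=\lim_n|x_n|,$$
where $x_n\in G_n$ is the initial part of $x$. By (11) the limit is uniform. So $|x-y|$ is an invariant metric inducing the compact product topology.

**Lemma 7.** *$\mathcal F(T)$ embeds isometrically into $\mathcal F(G)$.*

*Proof.* Since $Q_n\mathcal L_n\subset\prod_{k\le n}b_k\mathbb Z$, the maps $Q_n$ induce a 1-Lipschitz homomorphism $q:G\to T$. Every $t\in T$ has a preimage $x$ with $|x|=|t|$. To find one, lift $(t_0,\dots,t_n)$ to an element of $G_n$ of length at most $|t|$, pad it with zeros, and take a cluster point.

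Let $H=\ker q$, with its Haar probability measure. Define $S:T\to\mathcal F(G)$ by the Bochner integral
$$S(qx)=\int_H\big(\delta(x+h)-\delta(h)\big)\,dh .$$
This is well defined and $S(0)=0$. It is 1-Lipschitz, because any two points of $T$ have preimages at the same distance. Let $\bar S:\mathcal F(T)\to\mathcal F(G)$ and $\hat q:\mathcal F(G)\to\mathcal F(T)$ be the linearizations. They are contractions, and $\hat q\bar S\delta(t)=\delta(t)$ for all $t$. Hence $\bar S$ is an isometric embedding. ∎

### 6.3. Embedding $G$ into $L_1$

For $b>0$ let $z_b(t)=\operatorname{dist}(t,b\mathbb Z)$. Let $|d|\le b/2$, let $u$ be uniform on $\mathbb R/b\mathbb Z$, and put $W=z_b(d+u)-z_b(u)$. Inspecting the four intervals on which $W$ is affine in $u$ gives its law. With probability $1-2|d|/b$ it equals $\pm|d|$, with equally likely signs. With the remaining probability it is uniform on $[-|d|,|d|]$. Thus $W$ is symmetric, $|W|\le|d|$, and $\mathbb E|W|=|d|(1-|d|/b)$.

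By symmetry, $\mathbb E|a+W|=\mathbb E\max(|a|,|W|)$ for $a\in\mathbb R$. Therefore
$$\Big(1-\frac{|d|}b\Big)\max(|a|,|d|)\le\mathbb E|a+W|\le\max(|a|,|d|). \tag{12}$$

**Lemma 8.** *The numbers $b_k$ can be chosen so that $G$ embeds into $L_1[0,1]$ with distortion at most $4$.*

*Proof.* Put $c_n=\frac14+2^{-n-2}$. We construct inductively numbers $b_n$, probability spaces $\Omega_n$, and maps $\Phi_n:G_n\to L_1(\Omega_n)$ with the following properties.

* **(a)** $\|\Phi_n(x)-\Phi_n(y)\|$ depends only on $x-y$. We denote it by $D_n(x-y)$.
* **(b)** $c_n|x|\le D_n(x)\le|x|$.
* **(c)** $D_n(x)/|x|\to1$ as $x\to0$.

Take $b_0=1$, $\Omega_0=\mathbb R/\mathbb Z$ and $\Phi_0(x)(u)=z_1(x+u)$. Then $D_0(x)=|x|(1-|x|)$ with $|x|\le\frac12$, so (a)–(c) hold.

Suppose $\Phi_n$ is given. Put $N=2^n$, and regard $\Phi_n$ and $D_n$ as periodic maps on $V_n=\ell_1^N$. The quotient map $V_n\to G_n$ preserves the length of small vectors, and $2c_{n+1}<1$. So by (c) there is $\rho>0$ such that
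$$D_n(v)\ge2c_{n+1}\|v\|\quad\text{whenever }\|v\|\le2\rho. \tag{13}$$
Choose $b=b_{n+1}>0$ with
$$Nb\le\min\{2^{-n},\ \rho(1-c_{n+1}/c_n)\}.$$

Let $U=(\mathbb R/b\mathbb Z)^N$ with its Haar probability measure. For $u\in U$ put $\mathbf z(u)=(z_b(u_j))_j\in V_n$. Set $\Omega_{n+1}=\Omega_n\times U$ and
$$\Phi_{n+1}(a,d)(\cdot,u)=\Phi_n\big(a+\mathbf z(d+u)\big).$$
The right side is a continuous $L_1(\Omega_n)$-valued function of $u$, so it defines an element of $L_1(\Omega_{n+1})$. By translation invariance of the measure on $U$, property (a) holds with
$$D_{n+1}(a,d)=\mathbb E\,D_n(a+W),\qquad W=\mathbf z(d+u)-\mathbf z(u).$$

Represent $x\in G_{n+1}$ by $(a,d)\in V_{n+1}$ with $\|(a,d)\|=|x|$ and $|d_j|\le b/2$ for all $j$. This is possible because the norm is monotone in each $|d_j|$. Note that $\|W\|\le\sum_j|d_j|\le Nb/2\le\rho$. Summing (12) over the coordinates gives
$$\max\Big\{\frac12,\ 1-\frac{|x|}b\Big\}\,|x|\le\mathbb E\|a+W\|\le|x|. \tag{14}$$
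Since $D_n(v)\le\|v\|$, the upper bound in (b) follows.

For the lower bound, first suppose $\|a\|\le\rho$. Then (13) and (14) give $D_{n+1}(x)\ge c_{n+1}|x|$. Now suppose $\|a\|>\rho$, so that $|x|>\rho$. By (11), the class of $a+W$ in $G_n$ has length at least $|x|-Nb$. Hence
$$D_{n+1}(x)\ge c_n(|x|-Nb)\ge c_n(1-Nb/\rho)|x|\ge c_{n+1}|x|.$$

Finally, $\|a+W\|\le2|x|$ for every $u$. So (c) for $n$ gives $D_{n+1}(x)\ge(1-o(1))\,\mathbb E\|a+W\|$ as $x\to0$. Together with (14), this proves (c) for $n+1$ and completes the induction.

All the spaces $L_1(\Omega_n)$ sit naturally in $L_1(\Omega)$, where $\Omega$ is a countable product of circles. This space is isometric to $L_1[0,1]$. For $x\in G$,
$$\|\Phi_{n+1}(x_{n+1})-\Phi_n(x_n)\|\le\max_u\|\mathbf z(u)\|\le2^{-n}.$$
Thus $\Phi(x)=\lim_n\Phi_n(x_n)$ exists, and (b) gives
$$\tfrac14|x-y|\le\|\Phi(x)-\Phi(y)\|\le|x-y|.\qquad∎$$

*Proof of Theorem B.* The set $M=\Phi(G)\subset L_1[0,1]$ is compact, and $\mathcal F(M)$ is isomorphic to $\mathcal F(G)$ by Lemma 8. By Lemmas 7 and 6, it contains an isomorphic copy of every separable Banach space. ∎
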